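\documentclass[11pt]{amsart}

\usepackage[square,compress,comma,numbers,sort]{natbib}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\mEn}{\overline{\mathcal{E}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,{\rm d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The weak type constant for cubes]{On the growth of the weak type $(1,1)$ constant of the maximal function over cubes}
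\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract:} Let $\W_n$ be the best constant in the weak type $(1,1)$ inequality for the centered Hardy--Littlewood maximal function over cubes in $\R^n$. Stein \& Str\"omberg (1983) proved that $\W_n\le Cn\log n$, and Naor \& Tao (2010) showed that volume growth alone cannot give a better order. We prove that $\W_n\le Cn/(\log n)^{c}$ with absolute constants $C,c>0$. Thus neither factor of the Stein--Str\"omberg bound is sharp for cubes. The proof is probabilistic. We place a random cube around a point sampled from the function, reveal a few coordinates of that point, and run an energy increment argument. We do not determine the exact order of $\W_n$.\\

\section{Introduction}\label{s:introduction}

For $x\in\R^n$ and $\ell>0$ let $Q(x,\ell)$ be the closed cube with center $x$, side length $\ell$ and edges parallel to the axes. Write $\av{f}_A$ for the mean value of a function $f$ on a set $A$. The centered maximal function of $f\in L^1(\R^n)$ over cubes is
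\[
Mf(x):=\sup_{\ell>0}\,\av{|f|}_{Q(x,\ell)},
\]
and our subject is the dependence on $n$ of its weak type $(1,1)$ constant
\[
\W_n:=\sup_{\|f\|_1=1}\ \sup_{\lambda>0}\ \lambda\,\big|\{Mf>\lambda\}\big|.
\]

The classical covering lemmas give bounds exponential in $n$. Stein and Str\"omberg \cite{SS} lowered them to $Cn\log n$, for the balls of an arbitrary norm. Aldaz \cite{Aldaz} proved that $\W_n\to\infty$. His result was quantified by Aubrun \cite{Aubrun} and then by Iakovlev and Str\"omberg \cite{IS}, who obtained $\W_n\ge cn^{1/4}$. The growth is an endpoint phenomenon: Bourgain \cite{Bourgain} showed that for $p>1$ the norm of $M$ on $L^p(\R^n)$ is bounded uniformly in $n$. A detailed survey is \cite{DGM}.

We know of no published upper bound for $\W_n$ better than $Cn\log n$. To describe the obstacles, put
\[
M_0f(x):=\sup_{1\le\ell\le2}\av{|f|}_{Q(x,\ell)},
\]
and let $\W_n^0$ be the weak type $(1,1)$ constant of $M_0$.
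\begin{enumerate}
\item[(i)] The factor $\log n$ counts \textit{dyadic ranges} of side lengths. The localization theorem of Naor and Tao \cite{NT} reduces the problem to $\ell\in[1,n]$, so that $\W_n\le C\,\W_n^0\log n$.
\item[(ii)] The factor $n$ counts \textit{side lengths within one range}. The volume of a cube changes by a constant factor when $\ell$ changes by $1/n$, and a union bound gives $\W_n^0\le Cn$. Naor and Tao \cite{NT} constructed invariant metrics on abelian groups whose balls have measure comparable to $r^n$ and whose weak type constant has order $n\log n$. Any improvement must therefore use the shape of the cube.
\item[(iii)] The cube has \textit{parallel faces}, and its averages may become less regular as it grows. The mean of a $1$-periodic function over an interval of length $1$ does not depend on the position of the interval, but its mean over a slightly longer interval does. The lower bounds quoted above are all built on the integer lattice.
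\end{enumerate}

For Euclidean balls one can compare with the heat semigroup. This gave the bound $Cn$ in \cite{SS}, which was recently improved to $C\sqrt n\log n$ by Spector and Stockdale \cite{SpSt} and to $C\log\log n$ in \cite{WYZZZ}. These bounds do not apply to cubes, for which we consider the following problem.
\begin{quote}
{\bf Question.} \quad Is the bound $\W_n\le Cn\log n$, or at least the bound $\W_n^0\le Cn$, of the correct order?
\end{quote}
The answer to both parts is \emph{no}. Theorem~\ref{thm:single} improves the bound in item (ii) by a power of $\log n$. Theorem~\ref{thm:local} replaces the factor $\log n$ in item (i) by $\log\log n$, up to a smaller additive term. Together they give Theorem~\ref{thm:main}.

Section~\ref{s:main} states the results and explains the method and its limits. Section~\ref{s:proofs} contains the proofs, which are self-contained.

\section{Main Results}\label{s:main}

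Throughout, $n\ge2$, and $C,c$ denote positive absolute constants whose values may change.

\begin{theorem}\label{thm:main}
There exist $C,c>0$ such that for all $n\ge 2$
\[
\W_n\le \frac{Cn}{(\log n)^{c}}.
\]
\end{theorem}

Most of the work concerns one dyadic range of side lengths. The second part of the next theorem gives a stronger bound for functions that are not too large on a finer scale.

\begin{theorem}\label{thm:single}
There exist $C,c>0$ with the following properties.
\begin{itemize}
\item[(i)] $\W_n^0\le Cn(\log n)^{-c}$.
\item[(ii)] Let $\ep\in[n^{-1/2},2^{-8}]$ be a power of two and let $\lambda>0$. If $f\ge0$ is integrable and $\av{f}_D\le e^{2\ep n}\lambda$ for every dyadic cube $D$ of side $\ep$, then
\[
\lambda\,\big|\{M_0f>\lambda\}\big|\le Cn\,\ep^{1/4}\|f\|_1.
\]
\end{itemize}
\end{theorem}

Part (ii) and a Calder\'on--Zygmund decomposition give a localization estimate.

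\begin{theorem}\label{thm:local}
For every power of two $\ep\in[n^{-1/2},2^{-8}]$,
\[
\W_n\le C\Big(\W_n^0\log(1/\ep)+\ep^{1/4}\,n\log n\Big).
\]
\end{theorem}

\subsection{Discussion}

We first describe the proof of Theorem~\ref{thm:single}(i) informally. Sample a point $Y$ with density $f$, place a cube $B$ of side $\ell$ around it uniformly at random, and call $\log(\av{f}_B/\lambda)$ the \emph{level} of $B$. The weak type constant can have order $n$ only if, for many values of $\ell$, the level is often close to $0$ while a thin slab through $Y$ carries a substantial part of the mass of $B$. We measure this by a quadratic energy.

Such slabs make the level fall as $\ell$ grows, and the fall can be offset in two ways. The level may depend systematically on the position of $Y$ in $B$, but then it fluctuates too much to stay near $0$. Or the slabs may come in \emph{opposite pairs}, at distance almost exactly $\ell$, as in item (iii) above. A fixed measure on the line cannot have opposite pairs for most $\ell$. The difficulty is that the relevant measure is a section of $f$, which changes with $\ell$.

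We therefore reveal a few coordinates of $Y$. This produces a single finer section that serves a whole interval of values of $\ell$, and so has few opposite pairs. If the pairs were present before, the section must have changed, and the energy must have increased. A bounded number of such rounds doubles the energy, and there is room for $c\log\log n$ rounds.\\

\textit{Earlier ideas.} Passing to the random cube $B$ is the familiar change of measure by a likelihood ratio; for its use in the study of maxima see Dieker and Yakir \cite{DY}. Perturbing the noise to show that a log-density cannot be concentrated is the method of Eldan and Lee \cite{EL}; see also Shaposhnikov \cite{Shap}. Revealing random coordinates to stabilize conditional marginals is the pinning technique of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. The discretization of side lengths with ratio $e^{1/n}$ and the reduction to $\log n$ ranges go back to \cite{SS,NT}.\\

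\textit{Limits of the method.} We do not prove a bound of the form $n^{1-c}$, and the exponent $c$ that our argument gives in Theorem~\ref{thm:main} is very small. Revealing $N$ coordinates may move the level by about $N$. On the other hand, the number of coordinates in a boundary layer that contains $N'$ of them on average fluctuates only by $\sqrt{N'}$. The next round thus needs $N'$ larger than $N^2$, which limits the number of rounds to order $\log\log n$.\\

\textit{Discrete cubes.} A standard transference argument carries Theorem~\ref{thm:main} over to the lattice. For $a\in\ell^1(\Z^n)$ let $M_{\Z}a(z)$ be the supremum over $k\ge0$ of the mean of $|a|$ on $z+\{-k,\dots,k\}^n$.

\begin{corollary}\label{cor:discrete}
For all $a\in\ell^1(\Z^n)$ and $\lambda>0$,
\[
\lambda\,\#\{M_{\Z}a>\lambda\}\le Cn(\log n)^{-c}\|a\|_1.
\]
\end{corollary}

\section{Proofs}\label{s:proofs}

Since $\W_n$ is finite for each $n$, we may assume that $n$ exceeds a large absolute constant. We put $\kappa:=11\log n$, and call an event \emph{negligible} if its probability is $O(n^{-10})$. The letter $V$ always denotes a uniform random variable on $[0,1]$, independent of everything else.

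\subsection{Proof of Theorem~\ref{thm:single}}

Let $\delta$ be the power of two in $(1/(2n),1/n]$. We call $f$ \emph{admissible} if it is an even, compactly supported probability density that is constant on each dyadic cube of side $\delta$. Fix an admissible $f$ and $\lambda>0$. For a box $B$ write
\[
\av{B}:=\av{f}_B,\qquad g(B):=\log(\av{B}/\lambda).
\]
Some sides of $B$ may be single points, in which case the mean is taken in the remaining coordinates.

Let $Y$ have density $f$. For $\ell\in[1/2,4]$ and $p\in[0,1/2]$, an \emph{$(\ell,p)$-box} is a random box $B=I_1\times\dots\times I_n$ whose sides are independent given $Y$, with the following law. With probability $p$ the side $I_i$ is \emph{pinned}, that is, $I_i=\{Y_i\}$. Otherwise it is a \emph{uniformly placed} interval of length $\ell$, which means that the distance from its left endpoint to $Y_i$ is uniform on $[0,\ell]$.

Let $\PP_0$ be the infinite measure obtained by giving $Y$ Lebesgue measure in place of its law. Under $\PP_0$, the point $Y$ is uniform on $B$ given $B$. Hence the law of $B$ has density $\av{B}$ with respect to its law under $\PP_0$, and given $B$ the point $Y$ is distributed according to the normalized restriction of $f$ to $B$. This remains true when the side lengths differ between coordinates.

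Let $B^i$ be the product of the sides other than $I_i$, and let $B^i\times I$ be the box with $I_i$ replaced by $I$. The \emph{section} $\nu_i$ is the measure on $\R$ with density $t\mapsto\av{B^i\times\{t\}}$. Given $B^i$, the law of $Y_i$ is proportional to $\nu_i$. Define
\[
\Gamma_i:=g\big(B^i\times[Y_i-1,Y_i+1]\big),\qquad
s_i(m,t):=\frac{\nu_i[Y_i-t,Y_i]}{\nu_i[Y_i-t,Y_i-t+m]},\quad 0\le t\le m.
\]
Note that $s_i(m,t)\in[0,1]$ is nondecreasing in $t$ and nonincreasing in $m$. For $\ell\in[1,4]$, $h\in(0,1/10]$ and $w>0$, the \emph{energy} of the $(\ell,p)$-box and its mean over $\ell$ are
\begin{align*}
\En(\ell,p,h,w)&:=\frac1n\sum_{i=1}^n\E\big[\ind\{|\Gamma_i|\le w\}\,s_i(\ell,hV)\big],\\
\mEn(p,h,w)&:=\frac12\int_1^3\En(\ell,p,h,w)\dd\ell.
\end{align*}
Both lie in $[0,1]$ and are nondecreasing in $w$. Theorem~\ref{thm:single} follows from three propositions.

\begin{proposition}\label{prop:crossing}
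For $15/n\le h\le1/10$,
\[
\lambda\,\Big|\Big\{x:\sup_{1\le\ell\le2.1}\av{Q(x,\ell)}>e^2\lambda\Big\}\Big|
\le Cn\Big(\mEn(0,h,4\kappa)^{1/2}+(nh)^{-1/4}\Big).
\]
\end{proposition}

\begin{proposition}\label{prop:small}
We have $\mEn\big(0,(\log n)^{12}/n,(\log n)^4\big)\le C(\log n)^{-c}$.
\end{proposition}

\begin{proposition}\label{prop:bounded}
Let $\ep\in[n^{-1/2},2^{-8}]$ be a power of two. If $\av{D}\le e^{3\ep n}\lambda$ for every dyadic cube $D$ of side $\ep$, then $\mEn(0,\sqrt\ep,4\kappa)\le C\sqrt\ep$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
By monotone convergence and homogeneity we may assume that $f$ is a compactly supported probability density. Let $f_\delta$ be obtained by averaging $f$ on the dyadic cubes of side $\delta$, and put $\tilde f(x):=(f_\delta(x)+f_\delta(-x))/2$. Then $\tilde f$ is admissible. Every dyadic cube of side $\delta$ that meets $Q(x,\ell)$ lies in $Q(x,\ell+2\delta)$, so
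\[
M_0f(x)\le2e^2\sup_{1\le\ell\le2.1}\av{\tilde f}_{Q(x,\ell)}.
\]
Apply Proposition~\ref{prop:crossing} to $\tilde f$, with $\lambda/(2e^4)$ in place of $\lambda$. For part (i), take $h=(\log n)^{12}/n$ and use Proposition~\ref{prop:small}. For part (ii), note that $\tilde f$ inherits the hypothesis because $\delta\le\ep$, and that $2e^4\le e^{\ep n}$. Take $h=\sqrt\ep$ and use Proposition~\ref{prop:bounded}, together with $(nh)^{-1/4}\le\ep^{1/4}$.
\end{proof}

\subsection{Auxiliary lemmas}

The first lemma shows that the level is insensitive to a change of one side, and that a box can be recovered from a smaller box with more pinned sides. Primed symbols refer to the box $B'$.

\begin{lemma}\label{lem:levels}
\leavevmode
\begin{itemize}
\item[(i)] For each $i$, outside a negligible event determined by $(Y_i,B^i)$,
\[
\Big|\log\frac{\nu_i(I)}{m\lambda}-\Gamma_i\Big|\le\kappa
\]
for all intervals $I\ni Y_i$ and all numbers $m$ with $|I|,m\in[1/2,5]$. In particular, $|g(B^i\times I)-\Gamma_i|\le\kappa$.
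\item[(ii)] Let $1\le\ell'\le\ell\le4$, $p+\ell-\ell'\le p'\le1/2$ and $np'\ge30\log n$. From an $(\ell',p')$-box $B'$ one can produce an $(\ell,p)$-box $B\supset B'$, each side of $B$ being a function of the corresponding side of $B'$ and of independent randomness. For each $i$, outside a negligible event,
\[
|\Gamma_i-\Gamma_i'|\le30\,np'\log n.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Condition on $B^i$ and partition $\R$ into intervals $S$ of length $1/4$. Let $S^*$ be the union of $S$ and its $20$ neighbors on each side. Given $Y_i\in S$, the quantity $\nu_i(S\cap[Y_i,\infty))$ is uniform on $[0,\nu_i(S)]$. So the probability that $\nu_i[Y_i,Y_i+1/4]\le t\,\nu_i[Y_i-5,Y_i+5]$ is at most
\[
\frac1{\nu_i(\R)}\sum_St\,\nu_i(S^*)=41t.
\]
The same holds for $[Y_i-1/4,Y_i]$. Every interval $I$ under consideration contains one of these two intervals and is contained in $[Y_i-5,Y_i+5]$. Taking $t=n^{-10}$ proves (i).

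(ii) Condition on $Y_i=y$. The required law of the side of $B$ consists of an atom of mass $p$ at $\{y\}$ and of intervals whose left endpoint has density $(1-p)/\ell$ on $[y-\ell,y]$. If the side of $B'$ is not pinned, prolong it to the right to length $\ell$. This produces left endpoints with density $(1-p')/\ell'$ on $[y-\ell',y]$, and $(1-p')/\ell'\le(1-p)/\ell$ by assumption. If the side of $B'$ is pinned, it shows $y$, and we sample from the remaining part of the required law, which has mass $p'$.

To compare the levels, replace the $i$th sides of both boxes by one uniformly placed unit interval. Call the resulting boxes $\tilde B'\subset\tilde B$. The pair $(\tilde B',\tilde B)$ has density $\av{\tilde B'}$ with respect to its law under $\PP_0$. Therefore
\[
\E\big[\av{\tilde B}/\av{\tilde B'}\big]\le\int\av{\tilde B}\dd\PP_0=1,
\]
and $g(\tilde B)-g(\tilde B')\le\kappa$ outside a negligible event.

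For the other direction, outside a negligible event $B'$ has at most $2np'$ pinned sides, by the Chernoff bound, and every $Y_k$ is at distance more than $n^{-13}$ from $\delta\Z$. Suppose that a side is pinned in $\tilde B'$ but not in $\tilde B$. We can replace it by an interval of length $n^{-13}$ that lies in the side of $\tilde B$ and in the same cell of $\delta\Z$. This does not change $\av{\tilde B'}$. Comparing volumes, we get
\[
g(\tilde B')-g(\tilde B)\le n\log(\ell/\ell')+2np'\log(4n^{13})\le29\,np'\log n.
\]
The claim now follows from (i).
\end{proof}

Next we express the energy as a quadratic quantity. Let $J=[a,a+m]$ be a uniformly placed interval of length $m\in[1,5]$ containing $Y_i$, with offset $Y_i-a$ independent of everything else. Let $\pi$ be the normalized restriction of $\nu_i$ to $J$. It is the law of $Y_i$ given $(B^i,J)$. For $h\le1/10$ put
\[
\alpha_i:=\pi[a,a+h],\qquad
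\sigma_i:=\pi\big([a,a+h]\cup[a+m-h,a+m]\big),
\]
and let $J_V:=[Y_i-hV,Y_i-hV+m]$.

\begin{lemma}\label{lem:layers}
\leavevmode
\begin{itemize}
\item[(i)] Let $\chi(\cdot)$ be a bounded function of an interval. It may also depend on $B^i$, and on sides produced from those of $B^i$ as in Lemma~\ref{lem:levels}(ii). Then
\[
\E\big[\chi(J)\,\alpha_i^2\big]=\frac{2h}{m}\,\E\big[\chi(J_V)\,s_i(m,hV)\big].
\]
\item[(ii)] If $1\le\ell\le m$, then
\[
\frac1{nh}\sum_{i=1}^n\E\big[\ind\{|g(B^i\times J)|\le w\}\,\sigma_i^2\big]\le8\,\En(\ell,p,h,w+\kappa)+O(n^{-10}).
\]
\item[(iii)] Under the assumptions of Lemma~\ref{lem:levels}(ii), if $h\le h'\le 1/10$ and $w'\ge w+2\kappa+30\,np'\log n$, then
\[
\En(\ell,p,h,w)\le\En(\ell',p',h',w')+O(n^{-10}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The measure $\pi$ has no atoms, so $\alpha_i^2=2\int_a^{a+h}\pi[a,y]\,\pi({\rm d}y)$. This is the conditional expectation of $2\,\ind\{Y_i-a\le h\}\,s_i(m,Y_i-a)$ given $J$ and the other variables on which $\chi$ depends. It remains to use that $Y_i-a$ is uniform on $[0,m]$ and independent of $Y$ and of the sides.

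(ii) The square $\sigma_i^2$ is at most twice the sum of the squared masses of the two layers. Since $f$ is even, the two layers contribute equally. Now apply (i), Lemma~\ref{lem:levels}(i), and the inequality $s_i(m,\cdot)\le s_i(\ell,\cdot)$.

(iii) Take $m=\ell$ and $\chi(I):=\ind\{|g(B^i\times I)|\le w+\kappa\}$. We have $\alpha_i=\E[\alpha_i'\mid B^i,J]$, so Jensen's inequality gives $\E[\chi(J)\alpha_i^2]\le\E[\chi(J)\alpha_i'^2]$. By (i), applied to both boxes,
\[
\E\big[\chi(J_V)s_i(\ell,hV)\big]\le\E\big[\chi(J_V)s_i'(\ell,hV)\big]\le\E\big[\chi(J_V)s_i'(\ell',h'V)\big].
\]
By Lemma~\ref{lem:levels}, outside a negligible event $\ind\{|\Gamma_i|\le w\}\le\chi(J_V)\le\ind\{|\Gamma_i'|\le w'\}$.
\end{proof}

For a function $G$ of an $(\ell,p)$-box and a possibly random $t\in[0,\ell]$, write
\[
\E_i^tG:=\E\,G\big(B^i\times[Y_i-t,Y_i-t+\ell]\big).
\]
Thus $\E_i^0$ puts $Y$ on a face, $\E_i^{hV}$ puts it in a boundary layer of width $h$, and $\E_i^{\ell V}$ places the side uniformly. The next lemma is where the product structure of the cube gives a saving.

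\begin{lemma}\label{lem:edge}
For bounded measurable $G$ and $0<h\le\ell$,
\[
\Big|\sum_{i=1}^n\big(\E_i^{hV}G-\E_i^{\ell V}G\big)\Big|\le4\|G\|_\infty\sqrt{n/h}.
\]
\end{lemma}

\begin{proof}
Put $\zeta_i:=0$ if $I_i$ is pinned, and $\zeta_i:=(\ell/h)\ind\{Y_i-\min I_i\le h\}-1$ otherwise. These variables are independent and centered, with variances at most $\ell/h\le 4/h$. The sum in the statement equals $(1-p)^{-1}\E[G(B)\sum_i\zeta_i]$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

The last lemma bounds the energy by the mass that lies at distance almost exactly $\ell$ from $Y_i$. Define
\[
\rho_i:=\min\Big\{2\kappa,\ \log\frac{\nu_i[Y_i,Y_i+\ell]}{\nu_i[Y_i,Y_i+\ell-h]}\Big\}.
\]

\begin{lemma}\label{lem:balance}
For every interval $\mathcal I\subset[1,4]$, $p\le1/2$, $h\le1/10$ and $w\ge\kappa$,
\[
\int_{\mathcal I}\En(\ell,p,h,w)\dd\ell\le\int_{\mathcal I}\frac1n\sum_{i=1}^n\E\big[\ind\{|\Gamma_i|\le w+2\kappa\}\,\rho_i\big]\dd\ell+\frac{Cw}{\sqrt{nh}}.
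\]
\end{lemma}

\begin{proof}
Let $\phi(u):=\max\{-w-\kappa,\min\{u,w+\kappa\}\}$ and $G(B):=\phi(g(B))$. Put
\[
\Phi(v):=\int_0^v\phi(\log(u/\lambda))\dd u,\qquad T(\ell):=\E\big[\Phi(\av{B})/\av{B}\big],
\]
where $B$ is an $(\ell,p)$-box. Then $|T|\le2w$.

Condition on the set $P$ of pinned sides. Let $B_x$ be the box with sides $\{x_i\}$ for $i\in P$ and $[x_i-\ell,x_i]$ for $i\notin P$. The conditional value of $T(\ell)$ is $\int_{\R^n}\Phi(\av{B_x})\dd x$. The mean $\av{B_x}$ is Lipschitz in $\ell$, and almost everywhere
\[
\ell\,\partial_\ell\av{B_x}=\sum_{i\notin P}\Big(\av{B_x^i\times\{x_i-\ell\}}-\av{B_x}\Big).
\]
Multiply by $\Phi'(\av{B_x})=G(B_x)$, integrate over $x$, and average over $P$. We find that $T$ is Lipschitz and that almost everywhere
\[
\ell\,T'(\ell)=(1-p)\sum_{i=1}^n\big(\E_i^0G-\E_i^{\ell V}G\big).
\]
An integration by parts gives $|\int_{\mathcal I}\ell\,T'(\ell)\dd\ell|\le Cw$. With Lemma~\ref{lem:edge} this yields
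\begin{equation}\label{eq:flux}
\int_{\mathcal I}\frac1n\sum_{i=1}^n\big(\E_i^{hV}G-\E_i^0G\big)\dd\ell\le\frac{Cw}{\sqrt{nh}}.
\end{equation}

Now let $t=hV$. Let $u_t$, $u_0$ and $u_*$ be the values of $\log(\nu_i(I)/(\ell\lambda))$ for
\[
I=[Y_i-t,Y_i+\ell-t],\qquad I=[Y_i,Y_i+\ell],\qquad I=[Y_i,Y_i+\ell-t],
\]
respectively. Then $\E_i^{hV}G-\E_i^0G=\E[\phi(u_t)-\phi(u_0)]$ and $u_*\le\min\{u_0,u_t\}$. Outside a negligible event, all three numbers are within $\kappa$ of $\Gamma_i$ and $u_0-u_*\le\rho_i$. Moreover, $u_t-u_*=-\log(1-s_i(\ell,t))\ge s_i(\ell,t)$. Hence, outside that event,
\begin{align*}
\phi(u_t)-\phi(u_*)&\ge\ind\{|\Gamma_i|\le w\}\,s_i(\ell,t),\\
\phi(u_0)-\phi(u_*)&\le\ind\{|\Gamma_i|\le w+2\kappa\}\,\rho_i.
\end{align*}
Subtract these inequalities and insert the result in \eqref{eq:flux}. The negligible event contributes $O(wn^{-10})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:crossing}}

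Write $L_\ell(x):=\av{Q(x,\ell)}$ and $\ell^-:=e^{-1/n}\ell$. Then $L_m\le eL_\ell$ whenever $\ell^-\le m\le\ell$. Let $\psi(u):=\min\{1,(2-|u|)_+\}$. For $\ell\in[1,3]$ put
\[
G_\ell:=\psi\Big(\log\frac{L_\ell}{\lambda}\Big)\Big(\frac{L_{\ell^-}}{L_\ell}-1\Big),\qquad
\Delta(\ell):=\int_{\R^n}G_\ell\,(L_{\ell^-}-L_\ell)\dd x,
\]
with $G_\ell:=0$ where $L_\ell=0$. The function $G_\ell$ is continuous and even, and $|G_\ell|\le2$. As a function of the pair $(L_\ell,L_{\ell^-})$ it is Lipschitz with constant $C/\lambda$.

\emph{Counting crossings.} Fix $\ell_0\in[2.5e^{-1/n},2.5]$ and put $\ell_{j+1}:=\ell_j^-$. Let $\Omega$ be the set in the statement of the proposition. The set where $L_{\ell_0}>\lambda/e$ has measure at most $e/\lambda$. At any other point of $\Omega$, the sequence $L_{\ell_j}$ starts at a value at most $\lambda/e$ and exceeds $e\lambda$ at some index with $\ell_j\ge1$. It grows by a factor at most $e$ in each step. So it has a stretch that starts in $(\lambda/e,\lambda]$ and stays in $[\lambda/e,e\lambda]$ until it exceeds $e\lambda$. Consequently, at such a point,
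\[
\sum_{j:\,\ell_j\ge1}\ind\{\lambda/e\le L_{\ell_j}\le e\lambda\}\,\big|L_{\ell_{j+1}}-L_{\ell_j}\big|\ge\lambda.
\]
Since $\int L_{\ell_j}=1$, the Cauchy--Schwarz inequality bounds the integral of the $j$th term by $\Delta(\ell_j)^{1/2}$. Averaging over $\log\ell_0$, we obtain
\begin{equation}\label{eq:count}
\lambda|\Omega|\le e+n\int_1^{3}\Delta(\ell)^{1/2}\dd\ell.
\end{equation}

\emph{Estimation of $\Delta(\ell)$.} Fix $\ell$ and put $b:=h/5$, so that $\ell-\ell^-\le3/n\le b$. For $m\in[\ell^-,\ell]$, regard $G_\ell$ as a function of the center of an $(m,0)$-box. Its expectation is $\int G_\ell L_m=\E\av{G_\ell}_{Q(Y,m)}$. Since $f$ and $G_\ell$ are even, opposite faces contribute equally to the derivative in $m$, and so
\[
m\frac{\rm d}{{\rm d}m}\int G_\ell L_m=\sum_{i=1}^n\big(\E_i^0G_\ell-\E_i^{mV}G_\ell\big).
\]
Here the expectations refer to the $(m,0)$-box. The interval $[\ell^-,\ell]$ has logarithmic length $1/n$, so Lemma~\ref{lem:edge} gives
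\begin{equation}\label{eq:Delta}
\Delta(\ell)\le\sup_{\ell^-\le m\le\ell}\ \frac1n\sum_{i=1}^n\big|\E_i^0G_\ell-\E_i^{bV}G_\ell\big|+\frac{C}{\sqrt{nh}}.
\end{equation}

The $i$th term is at most $\E|G_\ell(x)-G_\ell(x')|$, where the centers $x,x'$ agree except that $x_i=Y_i+m/2$ and $x_i'=x_i-bV$. The law of the remaining coordinates has density at most $e$ with respect to their law for the $(\ell,0)$-box. At the cost of a factor $e$, we may thus assume that they are the centers of the sides of an $(\ell,0)$-box $B$, with section $\nu_i$. Put
\[
S:=[Y_i-2b,Y_i+2b]\cup[Y_i+\ell-2b,Y_i+\ell+2b],\qquad S_0:=[Y_i+2b,Y_i+\ell-2b].
\]
For either of the lengths $\ell$ and $\ell^-$, the intervals centered at $x_i$ and $x_i'$ differ only inside $S$. Hence $L_\ell$ and $L_{\ell^-}$ change by at most $e\,\nu_i(S)$ between $x$ and $x'$.

If $G_\ell(x)\ne G_\ell(x')$, then $|\log(L_\ell/\lambda)|\le2$ at one of the two centers. Both intervals of length $\ell$ contain $S_0$ and $Y_i$. It follows that $\nu_i(S_0)\le C\lambda$ and, outside a negligible event, $|\Gamma_i|\le2+\kappa$. Therefore, outside that event,
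\[
|G_\ell(x)-G_\ell(x')|\le C\,\ind\{|\Gamma_i|\le2+\kappa\}\min\Big\{1,\frac{\nu_i(S)}{\nu_i(S_0)}\Big\}.
\]

Let $J=[a,a+\ell+h]$ be a uniformly placed interval containing $Y_i$, and let $\sigma_i$ be as in Lemma~\ref{lem:layers}. The event $F:=\{2b\le Y_i-a\le3b\}$ is independent of $(Y,B)$ and has probability at least $b/4$. On $F$ we have $S\subset J$, and $J\setminus S_0$ lies in the two end layers of width $h=5b$. So on $F$ the minimum above is at most $\min\{1,\sigma_i/(1-\sigma_i)\}\le2\sigma_i$. Since also $\PP(F\mid B^i,J)\le\sigma_i$, we get
\[
\E|G_\ell(x)-G_\ell(x')|\le\frac Ch\,\E\big[\ind\{|g(B^i\times J)|\le3\kappa\}\,\sigma_i^2\big]+O(n^{-10}).
\]
By \eqref{eq:Delta} and Lemma~\ref{lem:layers}(ii),
\[
\Delta(\ell)\le C\,\En(\ell,0,h,4\kappa)+C(nh)^{-1/2}.
\]
Inserting this in \eqref{eq:count} and using Jensen's inequality proves the proposition.\qed

\subsection{Proof of Proposition~\ref{prop:small}}

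Let $N_0:=(\log n)^2$ and $N_{k+1}:=N_k^8$. Let $k_*$ be the largest index with $N_{k}\le n^{1/16}$. For large $n$ we have $k_*\ge\frac13\log\log n$. Put $p_0:=0$ and
\[
p_k:=\frac{N_k}{n}\quad(k\ge1),\qquad w_k:=N_k^2,\qquad h_k:=\frac{N_k^6}{n},\qquad\tau_k:=\frac{N_k^7}{n}.
\]
Write $\En_k(\ell):=\En(\ell,p_k,h_k,w_k)$ and $\mEn_k:=\mEn(p_k,h_k,w_k)$. We shall find an absolute constant $K$ such that
\begin{equation}\label{eq:halving}
\mEn_j\le\tfrac12\,\mEn_{j+K}+C/N_0\qquad\text{whenever }j+K\le k_*.
\end{equation}
Since $\mEn_k\le1$, iterating \eqref{eq:halving} gives
\[
\mEn_0\le2^{-\lfloor k_*/K\rfloor}+2C/N_0\le C(\log n)^{-c},
\]
which is the proposition. Fix $A\ge2$ so large that $\theta:=(1+\log A)/A\le1/1536$, and let $K:=\lceil768A\rceil$.

\emph{A chain of boxes.} Put $r:=j+K$ and $H:=h_r/3$. Let $\ell_r$ be uniform on $[1,3]$, and define
\[
\ell_k:=\ell_{k+1}+\tau_k\xi_k,\qquad k=r-1,\dots,j,
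\]
where the $\xi_k$ are independent and uniform on $[0,1]$. For $j\le k<r$ we have $\ell_k-\ell_r\le H$, $h_k\le H$ and $p_{k+1}\ge p_k+\tau_k$. Given the lengths, let $B_r$ be an $(\ell_r,p_r)$-box. Using Lemma~\ref{lem:levels}(ii) repeatedly, produce from it boxes $B_r\subset B_{r-1}\subset\dots\subset B_j$, where $B_k$ is an $(\ell_k,p_k)$-box. Denote by $\Gamma_{i,k}$ and $\rho_{i,k}$ the quantities $\Gamma_i$ and $\rho_i$ for $B_k$, the latter with $h=h_k$. Outside a negligible event,
\begin{equation}\label{eq:blur}
|\Gamma_{i,k}-\Gamma_{i,j}|\le60N_k\log n,\qquad j\le k\le r.
\end{equation}
Since $0\le\En_j\le1$, we have $\mEn_j\le\E\,\En_j(\ell_j)+H$. Also $H\le1/N_0$, so Lemma~\ref{lem:layers}(iii) gives
\begin{equation}\label{eq:monotone}
\mEn_j\le\E\,\En_k(\ell_k)+C/N_0,\qquad j\le k<r.
\end{equation}

For each $i$, let $J=[a,a+\ell_r+2H]$ be a uniformly placed interval containing $Y_i$, and let $E$ be the union of its two end layers of width $3H$. We suppress the index $i$ in the following notation. Let $\mathcal F_k$ be generated by the lengths, $J$, and $B_j^i,\dots,B_k^i$. The law $\pi_k$ of $Y_i$ given $\mathcal F_k$ is the normalized restriction to $J$ of the section of $B_k$. In particular, $(\pi_k)_{j\le k\le r}$ is a martingale. Let $\omega_k$ be the restriction of $\pi_k$ to $E$, and let $\sigma_k:=\pi_k(E)$. Finally, put
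\[
\chi:=\ind\{|g(B_j^i\times J)|\le2w_{r-1}\},\qquad
\A[Z]:=\frac1{nH}\sum_{i=1}^n\E[\chi Z],\qquad\Xi:=\A[\sigma_r^2].
\]
The weight $\chi$ is $\mathcal F_j$-measurable, so $\A[\sigma_k^2]\le\Xi$ for all $k$. By \eqref{eq:blur} and Lemma~\ref{lem:levels}(i), outside a negligible event,
\begin{equation}\label{eq:windows}
\ind\{|\Gamma_{i,k}|\le w_k+2\kappa\}\le\chi\le\ind\{|g(B_r^i\times J)|\le w_r-\kappa\},\qquad j\le k<r.
\end{equation}
The second inequality and Lemma~\ref{lem:layers}(ii), with $h=h_r=3H$, yield
\begin{equation}\label{eq:top}
\Xi\le24\,\mEn_r+O(n^{-8}).
\end{equation}

Let $T_k(x):=(1-|x|/(2h_k))_+$. For a finite signed measure $\omega$ define
\[
\mathsf D_k(\omega):=\iint T_k(z-y)\,\omega({\rm d}y)\,\omega({\rm d}z),\qquad
\mathsf O_k(\omega):=\iint T_k(z-y-\ell_k)\,\omega({\rm d}y)\,\omega({\rm d}z).
\]
The first form counts nearby pairs and the second counts opposite pairs.

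\emph{Each round forces opposite pairs.} Fix $k$ with $j\le k<r$. Given the $\xi$'s, the length $\ell_k$ is uniform on an interval of length $2$ contained in $[1,4]$. Also $w_k/\sqrt{nh_k}=1/N_k$. By \eqref{eq:monotone} and Lemma~\ref{lem:balance},
\[
\mEn_j\le\frac1n\sum_{i=1}^n\E\big[\ind\{|\Gamma_{i,k}|\le w_k+2\kappa\}\,\rho_{i,k}\big]+\frac C{N_0}.
\]
Given $Y$, the lengths and the boxes, the event $\{Y_i\le a+H\}$ has probability at least $H/4$. Using \eqref{eq:windows}, we get
\begin{equation}\label{eq:rho}
\mEn_j\le4\,\A\big[\rho_{i,k}\,\ind\{Y_i\le a+H\}\big]+C/N_0.
\end{equation}

For $y\in[a,a+H]$ put
\[
u(y):=\pi_k[y,y+\ell_k-h_k],\qquad v(y):=\pi_k[y+\ell_k-h_k,y+\ell_k].
\]
Both intervals lie in $J$, and the complement in $J$ of the first one lies in $E$. When $Y_i=y$ we have $\rho_{i,k}\le\log(1+v(y)/u(y))$. We distinguish two cases.

If $u(y)\ge1/A$, then $\rho_{i,k}\le Av(y)$. Since $T_k\ge1/2$ on $[-h_k,0]$,
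\[
\int_a^{a+H}v(y)\,\pi_k({\rm d}y)\le2\,\mathsf O_k(\omega_k).
\]
If $u(y)<1/A$, then $\sigma_k\ge1-u(y)\ge1/2$. In this case $q(y):=\pi_k[y,a+H]\le u(y)<1/A$, and $\rho_{i,k}\le\log(1/q(y))$. The map $q$ sends the restriction of $\pi_k$ to $[a,a+H]$ to Lebesgue measure on $[0,q(a)]$. So these values of $y$ contribute at most
\[
\ind\{\sigma_k\ge1/2\}\int_0^{1/A}\log(1/q)\dd q\le4\theta\sigma_k^2.
\]
Combining the two cases with \eqref{eq:rho}, we arrive at
\begin{equation}\label{eq:forced}
\mEn_j\le8A\,\A[\mathsf O_k(\omega_k)]+16\theta\,\Xi+C/N_0.
\end{equation}

\emph{Opposite pairs force an increment.} With $\varphi(x):=\omega[x,x+2h_k]$ we have
\[
\mathsf D_k(\omega)=\frac1{2h_k}\int\varphi(x)^2\dd x,\qquad
\mathsf O_k(\omega)=\frac1{2h_k}\int\varphi(x)\varphi(x+\ell_k)\dd x.
\]
Hence $\mathsf D_k+\mathsf O_k$ is a nonnegative quadratic form, and so it is convex. By the martingale property,
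\[
\A[\mathsf D_k(\omega_k)]+\A[\mathsf O_k(\omega_k)]\le\A[\mathsf D_k(\omega_{k+1})]+\A[\mathsf O_k(\omega_{k+1})].
\]

The last term is small, because $B_{k+1}$ does not depend on $\xi_k$. Indeed, given $(\ell_{k+1},B_{k+1}^i,J)$, the length $\ell_k$ is uniform on an interval of length $\tau_k$. Moreover $\int T_k=2h_k$ and $\E\sigma_{k+1}=6H/(\ell_r+2H)\le6H$ given the lengths. Dropping $\chi$, we obtain
\[
\A[\mathsf O_k(\omega_{k+1})]\le\frac1{nH}\sum_{i=1}^n\frac{2h_k}{\tau_k}\,\E\sigma_{k+1}^2\le\frac{12}{N_k}.
\]
For nonnegative $\omega$ we have $\mathsf D_k(\omega)\le\mathsf D_{k+1}(\omega)\le\omega(\R)^2$. The differences therefore telescope, and
\begin{equation}\label{eq:budget}
\sum_{k=j}^{r-1}\A[\mathsf O_k(\omega_k)]\le\A[\mathsf D_r(\omega_r)]+\frac{24}{N_0}\le\Xi+\frac{24}{N_0}.
\end{equation}

\emph{Conclusion.} Average \eqref{eq:forced} over the $K$ values of $k$, and use \eqref{eq:budget} and \eqref{eq:top}. This gives
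\[
\mEn_j\le24\Big(\frac{8A}{K}+16\theta\Big)\mEn_r+\frac C{N_0}\le\frac12\,\mEn_r+\frac C{N_0},
\]
which is \eqref{eq:halving}.\qed

\subsection{Proof of Proposition~\ref{prop:bounded}}

Put $h:=\sqrt\ep$ and $\Lambda:=e^{3\ep n}\lambda$. Let $B$ be an $(\ell,0)$-box with $\ell\in[1,3]$. Let $S_i$ be the left end layer of $I_i$ of width $h$, and let $\alpha_i:=\PP(Y_i\in S_i\mid B)$. By Lemma~\ref{lem:levels}(i) and Lemma~\ref{lem:layers}(i), with $J=I_i$,
\begin{equation}\label{eq:alpha}
\En(\ell,0,h,4\kappa)\le\frac{\ell}{2nh}\,\E\Big[\ind\{|g(B)|\le5\kappa\}\sum_{i=1}^n\alpha_i^2\Big]+O(n^{-10}).
\end{equation}
Fix $B$ with $|g(B)|\le5\kappa$, and put $\varphi_i:=\ind_{I_i}\exp(\alpha_i\ind_{S_i})$. By Jensen's inequality for the law of $Y$ given $B$,
\[
\exp\Big(\sum_{i=1}^n\alpha_i^2\Big)\le\frac1{\ell^n\av{B}}\int f(y)\prod_{i=1}^n\varphi_i(y_i)\dd y\le\frac{\Lambda}{\ell^n\av{B}}\prod_{i=1}^n\int\varphi_i^*.
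\]
Here $\varphi_i^*$ equals, on each dyadic interval of length $\ep$, the supremum of $\varphi_i$ over that interval. We have
\[
\int\varphi_i^*\le\ell+2\ep+(e^{\alpha_i}-1)(h+2\ep)\le\ell\exp(2\ep+6h\alpha_i).
\]
Since $\kappa\le\ep n$, it follows that $\sum_i\alpha_i^2\le C\ep n+6h\sum_i\alpha_i$. As $\E\alpha_i=h/\ell$, the right-hand side of \eqref{eq:alpha} is at most $C(\ep/h+h)\le C\sqrt\ep$.\qed

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $f\ge0$ with $\|f\|_1=1$, and let $\lambda>0$. Write $\ep=2^{-s}$ and $\Lambda:=e^{2\ep n}\lambda$, and let $r$ be the least integer with $2^r\ge4n$. For $j\in\Z$, let $M_j$ be the maximal operator over side lengths in $[2^j,2^{j+1}]$. Let $\Omega_j(t)$ be the union of the dyadic cubes of side at least $2^j$ on which the mean of $f$ exceeds $t$. These sets decrease in $j$.

Dilate the maximal dyadic cubes with mean above $\lambda$ by the factor $1+2^{1-r}$, and those with mean above $\Lambda$ by the factor $1+2\ep$, in each case about their centers. The union $X$ of the closed dilates satisfies
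\[
|X|\le e^{1/2}/\lambda+e^{2\ep n}/\Lambda\le3/\lambda.
\]
If $x\notin X$ and $\ell\le2^{j+1}$, then $Q(x,\ell)$ does not meet $\Omega_{j+r}(\lambda)\cup\Omega_{j+s}(\Lambda)$.

The part of $f$ outside $\Omega_{j-r}(\lambda)$ has mean at most $\lambda$ on each dyadic cube of side $2^{j-r}$. Its contribution to $M_jf$ is thus at most $(1+2^{1-r})^n\lambda\le2\lambda$. So outside $X$ we have $M_jf\le2\lambda+M_jf_j'+M_jf_j''$, where
\[
f_j':=f\,\ind_{\Omega_{j-s}(\Lambda)\setminus\Omega_{j+s}(\Lambda)},\qquad
f_j'':=f\,\ind_{\Omega_{j-r}(\lambda)\setminus(\Omega_{j+r}(\lambda)\cup\Omega_{j-s}(\Lambda))}.
\]
Since the sets are nested, $\sum_j\|f_j'\|_1\le2s$ and $\sum_j\|f_j''\|_1\le2r$. The function $f_j''$ has mean at most $\Lambda$ on every dyadic cube of side $\ep2^j$, so Theorem~\ref{thm:single}(ii) applies to it after rescaling. Summing over $j$,
\[
\lambda\,\big|\{Mf>4\lambda\}\big|\le3+2s\,\W_n^0+Cr\,n\,\ep^{1/4}.
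\]
As $r\le C\log n$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Theorem~\ref{thm:local}, choose a power of two $\ep$ comparable to $(\log n)^{-8}$. By Theorem~\ref{thm:single}(i),
\[
\W_n\le\frac{Cn\log\log n}{(\log n)^c}+\frac{Cn}{\log n}.
\]
Decreasing $c$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
For $\eta\in(0,1)$ put $f:=\eta^{-n}\sum_z|a(z)|\,\ind_{Q(z,\eta)}$, so that $\|f\|_1=\|a\|_1$. If $x\in Q(z,1-\eta)$, then $Q(x,2k+1)$ contains $Q(z',\eta)$ for every $z'\in z+\{-k,\dots,k\}^n$. Hence $Mf\ge M_{\Z}a(z)$ on $Q(z,1-\eta)$, and
\[
\lambda(1-\eta)^n\,\#\{M_{\Z}a>\lambda\}\le\W_n\|a\|_1.
\]
Let $\eta\to0$ and apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
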